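\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{step}{Step}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\In}{In}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\title[Rational points on Calabi--Yau varieties]{Rational points on Calabi--Yau varieties and on $F$-split varieties with trivial canonical divisor over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
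\begin{abstract}
We prove that for each $n$ there is an integer $q_n$ such that every geometrically connected smooth $F$-split projective $n$-fold with numerically trivial canonical divisor over a finite field with at least $q_n$ elements has a rational point. It follows that the conjecture of Patakfalvi and Zdanowicz on rational points holds for all Calabi--Yau varieties in the strict sense, ordinary or not, in every dimension and every characteristic. The proof rests on two theorems. The first produces a rational point as soon as the field is large compared with the ratio between the volume of some big divisor and the $n$-th power of its generic Seshadri constant. The second shows that, in the $F$-split case, there is a big divisor for which this ratio is bounded in terms of $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Rational points over finite fields}
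Over a finite field, torsors under abelian varieties \cite{Lan55} and smooth Fano varieties \cite{Esn03} always have rational points. A variety with trivial canonical divisor need not have one: take $\sum_{i=0}^{p-2}x_i^{p-1}=0$ over $\mathbb F_p$ with $p\ge5$. The Lang--Weil estimate and the Weil conjectures give a point when the field is large compared with the degree or the Betti numbers. Patakfalvi and Zdanowicz conjectured that only the dimension matters.

\begin{conj}[\textup{\cite[\S1.3]{PZ19}}]\label{conj}
For each $n$ there is $q_n$ such that every geometrically connected smooth projective $n$-fold $X$ over $\mathbb F_q$ with $K_X\sim0$ and $q\ge q_n$ has a rational point.
\end{conj}

They proved it for weakly ordinary threefolds of positive augmented irregularity. Here \emph{weakly ordinary} means that Frobenius is bijective on $H^n(X,\cO_X)$, which for $K_X\sim0$ is equivalent to $F$-splitting. Bernasconi and Filipazzi \cite{BF23} treated surfaces and several classes of threefolds with nef anti-canonical divisor; for K3 surfaces see also \cite{BT26}. Ejiri \cite[\S1.3]{Eji23} deduced from his splitting theorem that an $F$-split variety with $K_X\equiv0$ has a point if $q>19$ and the Albanese fibers have dimension at most two. These results all go through the classification of varieties of small dimension. Our main theorem removes the condition on the Albanese morphism.

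\begin{thm}\label{thm:main}
For each $n$ there is an integer $q_n$ with the following property. Let $X$ be a geometrically connected smooth $F$-split projective variety of dimension $n$ over $\mathbb F_q$ with $K_X\equiv0$. If $q\ge q_n$, then $X(\mathbb F_q)\ne\emptyset$.
\end{thm}

The integer $q_n$ is independent of the characteristic, and no characteristic is excluded.

\subsection{Applications}
For varieties with the cohomology of a Calabi--Yau or an irreducible symplectic manifold, the $F$-splitting can be dropped.

\begin{cor}\label{cor:CY}
Let $X$ be a geometrically connected smooth projective $n$-fold over $\mathbb F_q$ with $K_X\sim0$ and $q\ge q_n$. Suppose that either
\begin{enumerate}[$(a)$]
\item Frobenius is nilpotent on $H^i(X,\cO_X)$ for $0<i<n$ $($e.g., these groups vanish$)$, or
\item the algebra $H^*(X,\cO_X)$ is generated by one homogeneous element.
\end{enumerate}
Then $X(\mathbb F_q)\ne\emptyset$.
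\end{cor}

In particular, over an arbitrary finite field, the varieties in Theorem~\ref{thm:main} and Corollary~\ref{cor:CY} acquire a point over every extension of degree at least $\log_2q_n$.

\subsection{Positivity theorems}
For a big $\mathbb Q$-divisor $L$, let $\eps(L)$ be its moving Seshadri constant at the geometric generic point. Theorem~\ref{thm:main} combines the next two statements. In both, $X$ is a geometrically connected smooth projective $n$-fold over $\mathbb F_q$ with $n\ge2$ and $K_X\sim0$, and $C_n$ is a constant depending only on $n$.

\begin{thm}[\textup{see Section~\ref{sec:criterion}}]\label{thm:criterion}
If $q\ge C_n\big(\vol(L)/\eps(L)^n\big)^4$ for some big $\mathbb Q$-divisor $L$ on $X$, then $X(\mathbb F_q)\ne\emptyset$.
\end{thm}

\begin{thm}[\textup{see Section~\ref{sec:balanced}}]\label{thm:balanced}
If $X$ is weakly ordinary, then there is a big $\mathbb Q$-divisor $L$ on $X$ with $\vol(L)\le C_n\,\eps(L)^n$.
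\end{thm}

For Theorem~\ref{thm:criterion}, we construct a divisor over the diagonal of $X\times X$ that is a difference of two nef divisors of bounded size. The Hodge index theorem forces it to meet its Frobenius transform. This idea comes from the proof of the Riemann hypothesis for curves in \cite{MT58}.

For Theorem~\ref{thm:balanced}, we show that a large ratio produces a rational fibration with small fibers, and we subtract divisors coming from its base. The only obstruction is a bounded family of fibers whose limit has a valuation of log discrepancy zero. We exclude this by using the Cartier operator in place of resolution of singularities. This is the only step where weak ordinarity is needed.

Several ingredients have known models. In characteristic zero, the link between small Seshadri constants and fibrations goes back to \cite{EKL95,HK03}; see also \cite{AI20}. We replace the differentiation used there by Frobenius traces, in the spirit of \cite{MS14,Sch09}. Proposition~\ref{prop:gap} plays the role that the volume bounds of \cite{Bir23} would play over $\mathbb C$, and Lemma~\ref{lem:noplace} is close to the results of \cite{Dat17} on $F$-split valuation rings. Jets along the diagonal and normalized Seshadri constants were recently used by Xu \cite{Xu26} to bound Picard numbers and some Hodge numbers of complex Calabi--Yau varieties.

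\subsection{Questions}
We do not prove Conjecture~\ref{conj} in full. Our results do not cover varieties that are not weakly ordinary and on which Frobenius is not nilpotent on some $H^i(X,\cO_X)$ with $0<i<n$. Moreover, our $q_n$ is not effective.

\begin{ques}
Does Theorem~\ref{thm:balanced} hold without weak ordinarity? By Theorem~\ref{thm:criterion}, this would imply Conjecture~\ref{conj}.
\end{ques}

Section~\ref{sec:notation} fixes notation. Sections~\ref{sec:diagonal} and~\ref{sec:criterion} prove Theorem~\ref{thm:criterion}, and Sections~\ref{sec:fibration} and~\ref{sec:balanced} prove Theorem~\ref{thm:balanced}. The results on rational points are deduced in Section~\ref{sec:points}.

\section{Notation and terminology}\label{sec:notation}
Let $k=\mathbb F_q$ have characteristic $p$. We write $Q=p^e$ and $Q'=p^{e'}$. Until Section~\ref{sec:points}, $X$ is a geometrically connected smooth projective variety over $k$ of dimension $n\ge2$ with a nowhere vanishing $n$-form $\omega$, and $K:=k(X)$. For a $\mathbb Q$-divisor $D$, put $R(D):=\{h\in K\mid \dv h+D\ge0\}$. When $L$ is given, $R_j:=R(jL)$. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. A finite-dimensional space $W\ne0$ of rational functions defines, on a sufficiently high model, a nef Cartier divisor $[W]$ with $\cO([W])=W\cdot\cO$.

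Fix an uncountable algebraically closed field $\Bbbk\supset k$. A point of $X(\Bbbk)$ is \emph{generic} if it lies over the generic point of $X$. Generic points lie on every birational model, and they are all conjugate under $\mathrm{Aut}(\Bbbk/k)$.

\begin{defn}
Let $L$ be a big $\mathbb Q$-divisor. A \emph{nef part} of $L$ is a nef $\mathbb Q$-Cartier divisor $A\preceq\pi^*L$ on a normal projective birational model $\pi:Y\to X$. A curve $\gamma$ through a generic point $x$ is \emph{$t$-short at $x$} for $A$ if $A\cdot\gamma<t\mult_x\gamma$. We let $\eps(L)$ be the supremum of those $t$ for which some nef part has no $t$-short curve.

Let $Z\subseteq X_\Bbbk$ be a subvariety containing a generic point, and let $x\in Z$ be generic in $Z$ over a finitely generated field of definition. The \emph{width} $w_Z(L)$ is the supremum of $\frac1j\ord_x(s|_Z)$ over all $j>0$ and $s\in\Bbbk\otimes R_j$ with $s|_Z\ne0$.
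\end{defn}

Both $\eps$ and $w_Z$ are homogeneous and increasing for $\preceq$. Counting jets gives $\vol(L)\le w_X(L)^n$. We use the following facts.
\begin{enumerate}[(F1)]
\item If $\eps(L)>t$, then $\Bbbk\otimes R_j\to\cO_x/\m_x^{\lceil tj\rceil}$ is onto for generic $x$ and $j\gg0$. If $\eps(L)>2t$, this holds at any two distinct generic points simultaneously. (Perturb a nef part to an ample one and apply Serre vanishing on the blow-up.)
\item A divisor on a projective variety is pseudo-effective if it has non-negative degree on all curves outside a proper closed subset, or just on the very general member of each covering family of curves. For each $\eta>0$, a big $L$ has an ample nef part $A$ with $\pi^*L\cdot A^{n-1}\le(1+\eta)A^n$. These results of \cite{BDPP13} hold in all characteristics by \cite{Tak07}; see \cite[\S2]{FL17}.
\item If $\dim Z>0$ and $t>w_Z(L)$, then for every nef part $A$ the curves in $Z$ that are $t$-short at $x$ are dense in $Z$. Indeed, after perturbing $A$ to be ample, sections on $Z$ lift. So $A-tE$ is not pseudo-effective on the blow-up of $Z$ at $x$, and (F2) applies.
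\end{enumerate}

Let $C$ be the Cartier operator and put $\psi(h):=C(h\omega)/\omega$. Then $\psi(a^ph)=a\psi(h)$, and $\psi^e(R(QD))\subseteq R(D)$ for integral $D$. We extend $\psi$ semilinearly to perfect extensions of $k$. By Serre duality, $X$ is weakly ordinary if and only if $C\omega\ne0$.

Let $x_1,\dots,x_n\in K$ with $J:=dx_1\wedge\dots\wedge dx_n/\omega\ne0$. For $\beta\in[0,Q-1]^n$ put $\beta^*:=(Q-1-\beta_i)_i$. Expanding in the basis $x^\beta$ over the $Q$-th powers gives
\begin{equation}\label{eq:expand}
h=\sum_\beta x^\beta\big(J^{-1}\psi^e(Jx^{\beta^*}h)\big)^Q.
\end{equation}
We also use the bracket
$$[h_0,\dots,h_n]:=\sum_i(-1)^ih_i\,dh_0\wedge\dots\wedge\widehat{dh_i}\wedge\dots\wedge dh_n/\omega .$$
It satisfies $[gh_0,\dots,gh_n]=g^{n+1}[h_0,\dots,h_n]$, so it maps $R(D)^{\times(n+1)}$ to $R((n+1)D)$ for integral $D$.

Let $I$ be the ideal of the diagonal $\Delta\subset X\times X$. Put $z_i:=1\otimes x_i-x_i\otimes1$, so that $K\otimes_kK\subset K[[z]]$. Put $\mathcal P_e:=\mathrm{pr}_{1*}(\cO/I^{[Q]})$. Its $I$-adic graded pieces $T^j$, $0\le j<nQ$, are locally free quotients of $S^j\Omega_X$.

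\section{Sections vanishing along the diagonal}\label{sec:diagonal}
\subsection{Slopes and dimensions}
In this subsection $L$ is big with $\eps(L)>1$, and $\mathcal E_j$ denotes $S^j\Omega_X$ or $T^j$. Put $c_0:=2n(n+1)$.

\begin{lem}\label{lem:slope}
Let $\gamma:T\to X_\Bbbk$ be a non-constant map from a smooth projective curve whose image contains a generic point. After composing $\gamma$ with a power of Frobenius, each $\gamma^*\mathcal E_j$ is an iterated extension of line bundles of degree at most $c_0j\,L\cdot\gamma$.
\end{lem}
\begin{proof}
Let $M\subseteq\gamma^*\Omega_X$ be a subbundle with quotient $M'$. Let $\mathcal J$ be the ideal of the graph in $T\times X$, and let $\mathcal J^2\subseteq\mathcal J_1\subseteq\mathcal J$ correspond to $M$. The bundle $\cO/\mathcal J_1^l$ on $T$ has graded pieces $S^aM\otimes S^bM'$ with $a+\lfloor b/2\rfloor<l$. Its slope is therefore
$$\tfrac l{n+1}(\deg M+2\deg M')+o(l)=-\tfrac l{n+1}\deg M+o(l).$$
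By (F1), its twist by $2lL$ is generically generated for large divisible $l$. Hence $\deg M\le c:=2(n+1)L\cdot\gamma$.

After a Frobenius pullback, the genus $g$ of $T$ is at most $c/n$. Every quotient of $\gamma^*\Omega_X$ has slope at least $-c$, so Riemann--Roch gives a full flag whose graded pieces have degree at least $-c-g$. These degrees sum to zero, so each is at most $nc$. Now take monomials.
\end{proof}

\begin{lem}\label{lem:count}
Fix $\eta>0$. Let $l\gg0$ with $lL$ integral, and let $j\ge0$. If a $k$-subspace $W\subseteq H^0(X,\mathcal E_j(lL))$ spans a subsheaf of rank $r$, then
$$\dim W\le(1+\eta)\,r\vol(L)(l+c_0j)^n/n!.$$
\end{lem}
\begin{proof}
Take $(Y,A)$ as in (F2) and a very ample multiple $H$ of $A$. Cut $Y_\Bbbk$ by $n-1$ generic members of $|H|$, ending with a smooth curve $T$. Filter $W$ by the successive vanishing orders $a\in\mathbb N^{n-1}$ along this flag. The piece indexed by $a$ consists of sections of $\mathcal E_j(lL-|a|H)|_T$ spanning a subsheaf of rank at most $r$. By Lemma~\ref{lem:slope}, this subsheaf has slope at most $\mu_a:=(l+c_0j)L\cdot T-|a|H\cdot T$. So the piece has dimension at most $r(\mu_a+1)$, and it is zero if $\mu_a<0$. The sum over $a$ is asymptotic to
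$$\frac{r(l+c_0j)^n}{n!}\cdot\frac{(\pi^*L\cdot A^{n-1})^n}{(A^n)^{n-1}}.$$
Since $A^n\le\vol(L)$, the lemma follows.
\end{proof}

\subsection{Auxiliary sections}
\begin{prop}\label{prop:sections}
There are integers $a,a'$ depending only on $n$ with the following property. Let $L$ have coefficients in $\mathbb Z[1/p]$ and $\eps(L)>3n$. Let $Q\gg0$ and put $S:=R_{aQ}\otimes R_Q$.
\begin{enumerate}[$(1)$]
\item For some $j\ge Q$, the leading forms of $W_0:=S\cap I^j$ span a subsheaf of $S^j\Omega_X$ of at least half its rank.
\item There are $\sigma_1,\dots,\sigma_n\in S\cap I^{[Q]}$, $u\in R_{a'Q}\otimes R_Q$ and $\rho\in R_{(a'+na)Q}\otimes R_{(n+1)Q}$ such that $\ord_\Delta\rho<Q/4$ and
$$\rho\equiv uJ^Q\det(a_{ij})\bmod I^{[Q]}.$$
Here $\sigma_i\equiv\sum_ja_{ij}z_j^Q\bmod(I^{[Q]})^2$, with $a_{ij}\in K[z]$ of degree $<Q$ in each variable.
\item There are non-zero $g_0\in R_{(2a+2)Q}$ and $g_1\in R_{(n+1)(2a+2)Q}$ such that, for each $h\in K$ and $U_h:=\psi^e(hR_{2Q})$,
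$$g_0h\in R_{2aQ}\cdot U_h^Q,\qquad g_1h^{n+1}\in R_{2aQ}^{n+1}\cdot[U_h,\dots,U_h]^Q.$$
\end{enumerate}
\end{prop}
\begin{proof}
Order monomials by degree and then lexicographically, and call the smallest monomial of a series initial. For $W\subseteq S$, let $\In(W)$ be the union, over $j<3nQ$, of the initial monomials of degree $j$ of elements of the $K$-span of $W\cap I^j$.

Let $N$ be the number of monomials of degree $<3nQ$. By (F1), the image of $S$ modulo $I^{3nQ}$ has dimension at least $N\dim R_{aQ}$. By Lemma~\ref{lem:count}, the image of $W$ has dimension at most $(1+\eta')|\In(W)|\dim R_{aQ}$, and $S\cap I^{[Q]}$ has codimension at most $(1+\eta')Q^n\dim R_{aQ}$ in $S$. Here $\eta'\to0$ as $a\to\infty$. Fix a small $\eta=\eta(n)>0$. We can then choose $a$ so that, in degrees $<3nQ$, the set $\In(S)$ misses at most $\eta Q^n$ monomials, and $\In(S\cap I^{[Q]})$ misses at most $\eta Q^n$ monomials of $I^{[Q]}$. This gives (1).

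For (2), there is $\beta$ with $|\beta|\le Q/8n$ such that $z^\beta z_i^Q\in\In(S\cap I^{[Q]})$ for all $i$. For series with these initial monomials, $\det(a_{ij})$ has initial monomial $z^{n\beta}$. By multilinearity, we find $\sigma_i\in S\cap I^{[Q]}$ for which $\delta:=J^Q\det(a_{ij})$ has order at most $Q/8$. The determinant of $I^{[Q]}/(I^{[Q]})^2$ is trivialized by $\omega^Q$, so $\delta$ is a global section of $\cO(naQL)\boxtimes\cO(nQL)$ modulo $I^{[Q]}$.

Now work modulo $I^{[Q]}$, with $a'$ large and $h':=\dim R_{a'Q}$. The images of $R_{a'Q}\otimes R_Q$ and $R_{(a'+na)Q}\otimes R_{(n+1)Q}$ have dimension at least $Q^nh'$. The space of all sections of the second bidegree has dimension at most $(1+\eta)Q^nh'$. So the elements $u$ of the first image such that $u\delta$ lies in the second form a space of dimension at least $(1-\eta)Q^nh'$. Those of order at least $Q/8$ form a space of dimension at most $(1+\eta)(1-8^{-n}/n!)Q^nh'$. Hence some $u$ has order $<Q/8$, and we let $\rho$ lift $u\delta$.

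For (3), put $\zeta:=(z_1\cdots z_n)^{Q-1}$. Each of $\zeta$ and $\zeta z_i^Q$ has at least $Q^n$ monomial divisors, so it is a product of two members of $\In(S)$. By multilinearity, there are $\tau_0,\dots,\tau_n\in S\cdot S$ with
$$\tau_0\equiv b_0\zeta\bmod I^{[Q]},\qquad\tau_i\equiv\zeta\sum_jb_{ij}z_j^Q\bmod(I^{[Q]})^2\quad(i\ge1),$$
where $b_0,b_{ij}\in K$ and $b_0\det(b_{ij})\ne0$. Regard the first factor as constants, and put $f_i:=\psi^e(\tau_i\cdot(1\otimes h))$. At $z=0$ we have $f_0^Q=g_0h$ and $[f_0,\dots,f_n]^Q=g_1h^{n+1}$, with $g_0,g_1\in K^*$ independent of $h$. This gives the two relations. At any prime divisor we may take $h$ to be a local equation of $2QL$. Then $U_h$ is regular there, which bounds the poles of $g_0$ and $g_1$ as stated.
\end{proof}

\section{A criterion for the existence of a rational point}\label{sec:criterion}
In this section we prove Theorem~\ref{thm:criterion}. After scaling and perturbing $L$, we may assume that it is as in Proposition~\ref{prop:sections}. We have to find a point when $q/\vol(L)^4$ is large in terms of $n$. The letters $b,c,c_1,c_2$ denote positive integers depending only on $n$, and $c$ may change from line to line.

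Take $b$ such that $\sigma_i$, $u$, $\rho$ and $g:=g_0g_1$ have degree at most $bQ$ in each factor. Fix a power $m\ge4b$ of $p$ such that $mL$ is integral and $V:=R_m\ne0$. Then take $Q\gg m$.

\subsection{Local estimates}
Let $y,y'$ be $k$-embeddings of $K$ into an algebraically closed field $\mathbb K$ with a non-archimedean absolute value. For a finite-dimensional $W\subset K$, put $|W|_y:=\max_{s\in W}|s(y)|$. For $s\in R_j$ with $m\mid j$, put $\|s\|_y:=|s(y)|/|V|_y^{j/m}$. We define $\|W\|_y$, and the norm of an element of $R_i\otimes R_j$ at $(y,y')$, in the same way.

Take $s_0\in V$ with $|s_0(y)|=|V|_y$. Replacing $L$ by $L+\frac1m\dv s_0$ divides $R_j$ by $s_0^{j/m}$ and preserves these norms and Proposition~\ref{prop:sections}. So we may \emph{normalize at $y$}, that is, assume $1\in V$ and $|V|_y=1$. Put
$$\Gamma(y):=\big(\|R_{(n+2)(2a+2)Q}\|_y/\|g\|_y\big)^{1/Q}\ge1.$$

\begin{lem}\label{lem:peak}
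We have $\|[V,\dots,V]\|_y\ge\Gamma(y)^{-1}$, and $\|R_j\|_y\le\Gamma(y)^{4j/m}$ for each multiple $j\le(m-2)Q$ of $m$.
\end{lem}
\begin{proof}
Normalize at $y$. Both $|R_{2aQ}|/|g_0|$ and $|R_{2aQ}|^{n+1}/|g_1|$ are at most $\Gamma^Q$. If $h\in R_{(m-2)Q}$, then $U_h\subseteq V$. The second relation in Proposition~\ref{prop:sections}~(3), with $h=1$, gives the first claim. The first relation gives $|R_{(m-2)Q}|\le\Gamma^Q$, and taking powers gives the second claim.
\end{proof}

Put $\ell:=2n+1$, $G:=\Gamma(y)\Gamma(y')$ and
$$d=d(y,y'):=\max_{s,t\in R_{\ell m}}\|s\otimes t-t\otimes s\|_{(y,y')}.$$
Normalize at $y$. Choose $x_1,\dots,x_n\in V$ such that $J=[1,x_1,\dots,x_n]\in R_{\ell m}$ satisfies $|J(y)|=|[V,\dots,V]|_y\ge G^{-1}$. We evaluate $z_i$ at $(y,y')$ and put $|z|:=\max|z_i|$.

\begin{lem}\label{lem:taylor}
There is $c_1$ such that, if $d<G^{-c_1}$, then $|V|_{y'}=1$, $d\le G^c|z|$, and each $h\in R_{\ell m}$ satisfies
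\begin{gather*}
|h(y')-h(y)|\le d<\min\{1,|J(y)|\},\\
\Big|h(y')-h(y)-\sum_i\frac{\partial h}{\partial x_i}(y)z_i\Big|\le G^cd^2.
\end{gather*}
\end{lem}
\begin{proof}
For $s\in V$ we have $|s(y')^\ell-s(y)^\ell|\le d|V|_{y'}^\ell$ and $d<1$. Hence $|V|_{y'}=1$, and the first displayed line follows.

Let $D^{(\beta)}$ be the Hasse derivatives with respect to $x$. For $|\beta|<4n$ we have $J^cD^{(\beta)}h\in R_{cm}$. Indeed, by the chain rule it is locally, up to a unit, a universal polynomial in Hasse derivatives of order $<4n$ of $h$ and the $x_i$ with respect to \'etale coordinates. These derivatives have poles bounded by $(\ell+4n)mL$, since $mL$ is effective and integral. By Lemma~\ref{lem:peak}, $|D^{(\beta)}h(y)|\le G^c$. Put
$$r:=h-\sum_{|\beta|<4n}D^{(\beta)}h(y)\,(x-x(y))^\beta\in\mathbb K\otimes R_{4nm}.$$
Its coefficients in a $k$-basis are at most $G^c$, and it vanishes to order $4n$ at the point $y$ of $X_{\mathbb K}$.

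For $Q'\gg0$ put $l:=\lceil Q'/4\rceil$. Then $r^l\in\m_y^{[Q']}$. So $\psi^{e'}(Jx^{\beta^*}r^l)$ vanishes at $y$, lies in $\mathbb K\otimes R_{\ell m}$, and has coefficients at most $G^c$. Its value at $y'$ is thus at most $G^cd$. By \eqref{eq:expand}, $|r(y')|^l\le(G^cd)^{Q'}$. Letting $Q'\to\infty$ gives $|r(y')|\le G^cd^4$, which proves the second displayed line. Finally $d\le G^c\max\{|z|,d^2\}$, so $d\le G^c|z|$ if $c_1$ is large.
\end{proof}

\begin{lem}\label{lem:key}
There is $c_2$ such that, if $\|\rho\|>G^{c_2Q}d^Q$, then $d<G^{-c_1}$ and $\max_i\|\sigma_i\|\ge G^{-c_2Q}\|\rho\|d^Q$.
\end{lem}
\begin{proof}
Since $\|\rho\|\le G^Q$ by Lemma~\ref{lem:peak}, the first claim holds for $c_2>c_1$. Let $\sigma$ be one of $\sigma_i,u,\rho$, evaluated at $y$ in the first factor. By \eqref{eq:expand}, $\sigma=\sum x^\beta(f_\beta/J)^Q$, where the $f_\beta\in\mathbb K\otimes R_{\ell m}$ have coefficients at most $G^c$. By Lemma~\ref{lem:taylor}, $f_\beta/J$ differs at $y'$ from its linear Taylor polynomial by at most $G^cd^2$. Hence the truncation of $\sigma$ modulo $(z_1^Q,\dots,z_n^Q)^2$ has coefficients at most $G^{cQ}$, and it differs from $\sigma(y,y')$ by at most $G^{cQ}d^{2Q}$. So at $(y,y')$,
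$$\Big|\sigma_i-\sum_ja_{ij}z_j^Q\Big|\le G^{cQ}d^{2Q},\qquad|\rho|\le G^{cQ}\max\{|\det(a_{ij})|,d^Q\}.$$
For large $c_2$, the hypothesis gives $|\rho|\le G^{cQ}|\det(a_{ij})|$. Cramer's rule and $d\le G^c|z|$ then give $|\rho|d^Q\le G^{cQ}\max\{\max_i|\sigma_i|,d^{2Q}\}$. If $d\neq0$, the hypothesis excludes the second term.
\end{proof}

\subsection{Proof of the criterion}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We work on a sufficiently high normal projective model of $X\times X$. An absolute value on its function field gives a pair $(y,y')$. We identify the divisor $[W]$ with the function $\log|W|$ on absolute values. Sums, maxima and minima of Cartier divisors are then Cartier on a higher model. Let $E$ be the prime divisor given by $\ord_\Delta$.

\setcounter{step}{0}
\begin{step}
We construct a divisor concentrated over $\Delta$. Consider the Cartier divisors
$$\Phi:=\log\frac{\|\rho\|^2}{G^{2c_2Q}\max_i\|\sigma_i\|},\qquad\Psi:=\log\frac{\|\rho\|}{G^{c_2Q}d^Q}.$$
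By Lemma~\ref{lem:key}, $\Psi>0$ implies $\Phi\le\Psi$. Thus the effective divisors
$$N:=\max\{0,\min\{\Phi,\Psi\}\},\qquad N':=\max\{0,\Phi\}-N$$
are never both positive at an absolute value, so their supports are disjoint. At $\ord_\Delta$ we have $G=1$, and so $N\ge\frac Q2E$.

Clearing denominators, write $\Phi=[W]-[W']$ with $W,W'\subseteq R_{cQ}\otimes R_{cQ}$. Both $[W']$ and $[W']+N+N'=[W+W']$ are nef. Hence $[W']+N$ is nef: a curve outside $N$ meets $N$ non-negatively, and a curve in $N$ misses $N'$.

Put $A:=[R_{cQ}]$, let $A_1,A_2$ be its two pullbacks, and put $v:=A^n$. Then $0<v\le(cQ)^n\vol(L)$, and $N$ is a difference of two nef divisors that are at most $A_1+A_2$. We may also assume $D:=[W_0]\le A_1+A_2$.

By Proposition~\ref{prop:sections}~(1), $D$ restricts on the generic fiber of $E\to X$ to a linear system of dimension at least $Q^{n-1}/c$. Its initial monomials are too many to lie in a hyperplane, so it defines a generically finite map. A non-degenerate variety has degree greater than its codimension, and hence
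\begin{equation}\label{eq:lower}
N\cdot D^{n-1}\cdot A_1^n\ge Q^nv/c\ge v^2/(c\vol(L)).
\end{equation}
\end{step}

\begin{step}
Let $\phi$ be the $q$-th power Frobenius. Let $*$ denote pullback by the map $(y,y')\mapsto(y',\phi y)$, which has degree $q^n$. Thus $A_1^*=A_2$ and $A_2^*=qA_1$. We show that $N$ meets $N^*$.

Suppose not. Put $\Theta:=(D+A_2)^{n-1}(D^*+qA_1)^{n-1}$. The Gram matrix of $A_2,N,qA_1,N^*$ for the intersection form against $\Theta$ is
$$\begin{pmatrix}P&B\\{}^tB&P'\end{pmatrix},\qquad B=\begin{pmatrix}qA_1A_2\Theta&A_2N^*\Theta\\qA_1N\Theta&0\end{pmatrix}.$$
Intersection numbers of nef divisors are monotone, and $A_1^{n+1}=0$. So the entries of $P$ are $O(q^{n-1}v^2)$, and those of $B$ and $P'$ are $O(q^nv^2)$. By \eqref{eq:lower}, both off-diagonal entries of $B$ are at least $q^nv^2/(c\vol(L))$. The determinant is $(\det B)^2+O(q^{4n-1}v^8)$, which is positive when $q/\vol(L)^4$ is large.

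By the Hodge index theorem the matrix has at most one positive eigenvalue, so it is negative definite. This contradicts $A_2^2\Theta\ge0$.
\end{step}

\begin{step}
Take an absolute value centered in $N\cap N^*$. Then Lemma~\ref{lem:taylor} applies to $(y,y')$ and to $(y',\phi y)$. Normalize at $y$. This is also a normalization at $y'$, and $|[V,\dots,V]|_{y'}=|J(y)|$. Hence
$$|h(y)^q-h(y)|<\min\{1,|J(y)|\}\qquad(h\in R_{\ell m}).$$
So every such $h$ is integral at $y$ with residue in $k$. Taking $h=J$ shows that $|J(y)|=1$.

Consider the ring $\mathcal B:=(\bigcup_jR_{jm})[1/J]$, whose fraction field is $K$. By \eqref{eq:expand} with large $e$, it is generated by $R_{\ell m}$ and $1/J$. So it has a $k$-point. By \eqref{eq:expand} with $e=1$, it is free over $\mathcal B^p$, hence regular by Kunz's theorem. The Lang--Nishimura lemma now gives $X(k)\ne\emptyset$.\qedhere
\end{step}
\end{proof}

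\section{Fibrations with small fibers}\label{sec:fibration}
In this section and the next, $n$ is fixed, while $k$, $X$ and all other objects depend on an index $\nu\in\mathbb N$. We choose a non-principal ultrafilter on $\mathbb N$, and assertions are meant for almost all $\nu$. A sequence of positive numbers is \emph{bounded}, \emph{unbounded} or \emph{negligible} if its limit along the ultrafilter is finite, infinite or zero. \emph{Fixed} means independent of $\nu$. The threshold in ``$e\gg0$'' may depend on $\nu$.

Let $K_B\ne k$ be a subfield of $K$ that contains $k$ and is algebraically closed in $K$. Its \emph{fiber} $F\subset X_\Bbbk$ is the reduced fiber of $X\dashrightarrow B$ through a generic point $x$. Put $K_e:=K^QK_B$, and let $X\to X_e\to X^{(Q)}$ be the factorization of Frobenius through the normal variety with function field $K_e$. We identify divisors on $X_e$ with their pullbacks to $X$.

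\begin{defn}
For a $\mathbb Q$-Cartier divisor $D$ on a normal projective model $B$ of $K_B$, let $D_X$ be the closure of its pullback by $X\dashrightarrow B$. We call $D_X$ a \emph{base divisor} with field $K_B$ if $D$ is nef and big, and $D\cdot\gamma\ge\mult_x\gamma$ for every curve $\gamma\not\subseteq F$ through $x$.
\end{defn}

By the negativity lemma, the pullback of such a $D$ to a model of $X$ is at most the pullback of $D_X$.

\begin{prop}\label{prop:fibration}
Let $L$ be big with $n<\eps(L)\le2n$ and $w_X(L)$ unbounded. Then there is a field $K_B$ whose fiber $F$ has dimension $0<d<n$, with the following properties.
\begin{enumerate}[$(1)$]
\item $w_F(L)$ is bounded.
\item $\lambda H\preceq L$ for a base divisor $H$ and an unbounded $\lambda$.
\item $K_{X_e}\preceq\delta QL$ for a negligible $\delta$ and all $e\gg0$.
\end{enumerate}
\end{prop}

\subsection{Subvarieties of bounded width}
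Put $c_3:=n(n+1)+2$. Take $m\ge2c_3$ such that $mL$ is integral and $V:=R_m$ defines a birational map. Short curves refer to $A:=[V]/m$. In this subsection, sections have coefficients in $\Bbbk$.

Let $Z\subseteq X_\Bbbk$ be a subvariety containing a generic point. We call $Z$ \emph{adjoint} if there are $e$ and $h\in R_j$, with $j\le(n+1)(\operatorname{codim}Z)(Q-1)$, such that $\psi^e(h\,\cdot)$ preserves the ideal of $Z$ at its generic point and induces a non-zero map $\psi_Z^e$ on $\Bbbk(Z)$. By iteration, every multiple of $e$ has the same property.

A point of $Z$ is \emph{good} if it is generic in $Z$ over a chosen finitely generated field of definition of $Z$ and $h$. At a good point, $Z$ is smooth and $\psi_Z^e$ generates the module of $p^{-e}$-linear maps. Orders below are computed on $Z$.

\begin{lem}\label{lem:diff}
Let $Z$ be adjoint, let $x\in Z$ be good, and let $s\in R_j$ with $s|_Z\ne0$. Then there is $s'\in V$ such that, for all good $z$,
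$$\ord_xs'\le\tfrac{m-1}j\ord_xs,\qquad\ord_zs'\ge\tfrac{m-c_3}j\ord_zs-n.$$
Consequently, if $s\in V$ and $\ord_xs\le\mu m$, then there is $s''\in V$ with $s''(x)\ne0$ and $\ord_zs''\ge4^{-c_3\mu}\ord_zs-n\mu m$ for all good $z$.
\end{lem}
\begin{proof}
Take $e$ large and divisible, and put $l:=\lfloor(m-c_3+1)Q/j\rfloor$. There is $i\ge Q$ such that $s':=\psi^e(hs^lu)$ lies in $V$ for all $u\in R_i$. By (F1), $R_i$ generates $\cO_{Z,x}$ over its $Q$-th powers. So these $s'$ generate the smallest ideal $\mathfrak a\subseteq\cO_{Z,x}$ with $s^l\in\mathfrak a^{[Q]}$, and one of them has order at most $l\ord_x(s)/Q$. The bound at $z$ follows from $\m_z^{(r+n-1)Q}\subseteq(\m_z^r)^{[Q]}$.

For $j=m$, this operation lowers a positive order at $x$ by at least one. Repeating it at most $\mu m$ times gives $s''$.
\end{proof}

We call an adjoint $Z$ \emph{$t$-closed} if it contains every curve of $X_\Bbbk$ that is $t$-short at a good point of $Z$.

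\begin{lem}\label{lem:closed}
For each $t\ge1$ there is a $t$-closed $Z$ such that $w_Z(L)$ is bounded in terms of $n$ and $t$.
\end{lem}
\begin{proof}
The variety $X_\Bbbk$ is $t$-closed. Take a $t$-closed $Z$ of minimal dimension. Put $\mu_0:=1$ and $\mu_{i+1}:=4^{c_3\mu_i}(n\mu_i+t)$, and suppose that $w_Z(L)>2(\mu_n+n)$. By Lemma~\ref{lem:diff}, some $s\in V$ with $s|_Z\ne0$ has order at least $\mu_nm$ at a good point $x$.

Let $Z_i$ be the locus where $s$ has order at least $\mu_im$, taken in a smooth open subset of $Z$ that contains all good points and on which $s$ is regular. Choose nested components of $Z_n\subseteq\dots\subseteq Z_0$ through $x$. Two consecutive ones coincide. So for some $i$, a component $Z'\ni x$ of $Z_i$ lies in $Z_{i+1}$. Lemma~\ref{lem:diff} gives:
\begin{itemize}
\item[$(*)$] for each good $x''\notin Z_i$, some $s''\in V$ is non-zero at $x''$ and has order at least $tm$ along $Z'$.
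\end{itemize}

Let $x'$ be a very general point of $Z'$. It specializes to $x$, so it is good for $Z$. A curve $\gamma$ that is $t$-short at $x'$ lies in $Z$. By $(*)$ and B\'ezout's inequality, its very general point lies in $Z_i$. Hence $\gamma$ lies in the closure of $Z'$.

It remains to show that this closure is adjoint, which contradicts minimality. By $(*)$, the elements of $V$ of order at least $m$ along $Z'$ generate an $\m$-primary ideal $\mathfrak b$ of the regular local ring $(\cO_{Z,Z'},\m)$. Let $u$ be a longest product of such elements that is not in $\m^{[Q]}$. It has degree at most $nQ$, and $u\mathfrak b\subseteq\m^{[Q]}$. Choose generators of $\m$ in some $R_j$. Multiplying $u$ by a number of them that is bounded independently of $Q$, we obtain $u'\in(\m^{[Q]}:\m)\setminus\m^{[Q]}$. For large $Q$ it has degree at most $(n+1)(Q-1)$. The map $\psi_Z^e(u'\,\cdot)$ preserves $\m$ and is non-zero modulo $\m$, as required.
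\end{proof}

\subsection{The base of the fibration}
\begin{proof}[Proof of Proposition~\ref{prop:fibration}]
We divide the proof into five steps.
\setcounter{step}{0}
\begin{step}
We construct $F$. By Lemma~\ref{lem:closed}, there are fixed numbers $3n=t_1<t_2<\cdots$ tending to infinity and $t_i$-closed $Z_i$ with $w_{Z_i}(L)<t_{i+1}$. After conjugation, they have a common good point $x$. We have $\dim Z_1>0$ since $\eps(L)\le2n$, and $Z_i\subseteq Z_{i+1}$ by (F3). So there is $F$ with $Z_i=F$ for every large fixed $i$. This gives (1), and hence $F\ne X_\Bbbk$. Moreover, there is an unbounded $\lambda_0$ such that all curves that are $\lambda_0$-short at $x$ lie in $F$.

By (F3), $F$ is the closure of the union of the curves that are $t_i$-short at $x$, for large fixed $i$. So $F$ is invariant under $\mathrm{Aut}(\Bbbk/K)$, and its field of definition is purely inseparable over a subfield of $K$. Let $K_B$ be the algebraic closure of this subfield in $K$. Since $x$ is generic in $F$, the fiber of $K_B$ is $F$.

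Choose a model $B$ over which the closure $Y\subset\mathbb P(V)\times B$ of the image of $X$ is flat. Write $f:Y\to B$ and $b:=f(x)$. For large multiples $j$ of $m$, let $\mathcal V_j:=f_*\cO_Y(jA)$, of rank $N_j$. By \cite{KM76}, $c_1(\mathcal V_j)$ is polynomial in $j$, so $D:=\lim c_1(\mathcal V_j)/jN_j$ is a $\mathbb Q$-Cartier class. For a curve $T\to B_\Bbbk$, Riemann--Roch gives
$$D\cdot T=\frac{A^{d+1}\cdot(Y\times_BT)}{(d+1)A^d\cdot Y_b}.$$
In particular $D$ is nef.

Let $w\ge1$ be a fixed upper bound for $w_F(L)$. A non-zero section of $jA$ on $F\subset\mathbb P(V)$, or on a finite birational modification of $F$, has order at most $jw$ at $x$. Indeed, its powers times a fixed non-zero form are restrictions of forms on $\mathbb P(V)$.
\end{step}

\begin{step}
We describe $f$ near $x$; note that $f$ may be inseparable. The leading forms of $K\otimes K_B\subset K[[z]]$ span a graded subalgebra of $K[z]$. Hasse derivatives in the first factor preserve $K\otimes K_B$, and they act on leading forms as $\pm$ the Hasse derivatives in $z$. Over $\Bbbk$, a graded subalgebra stable under these has the form $\Bbbk[z_1^{q_1},\dots,z_r^{q_r}]$ after a linear change of variables, where the $q_i$ are powers of $p$ (\cite{Hir70}, \cite[\S3.1]{Kaw07}).

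Choose $\tau_i\in\cO_{B,b}$ with leading forms $z_i^{q_i}$. By flatness and Chevalley's lemma, they form a regular system of parameters. Put $P:=\max q_i$ and $\mathfrak c:=(\tau_i^{P/q_i})_i$. Then $\mathfrak c\cO_x\subseteq\m_x^P$. The formal germ $\Sigma=\{z_{r+1}=\dots=z_n=0\}$ is finite and surjective over the formal germ of $B$, and $\mathfrak c\cO_\Sigma$ is a reduction of $\m_\Sigma^P$. So, after a ramified cover, every arc at $b$ lifts to an arc at $x$ of multiplicity $\ord(\mathfrak c)/P$.
\end{step}

\begin{step}
Let $E_{\mathfrak c}$ be the exceptional divisor of the blow-up of $\mathfrak c$, and put $\lambda_1:=(\lambda_0-2w)/2(d+1)$, which we may take to be rational. We show that $D-\lambda_1E_{\mathfrak c}/P$ is nef.

It is enough to test smooth curves $T\to B_\Bbbk$ passing through $b$, and we may replace $T$ by a finite cover. Let $t_i$ be the points over $b$. By Step~2 we may assume that the arc at $t_i$ lifts to $x$ with multiplicity $\mu_i$, where $\sum\mu_i=E_{\mathfrak c}\cdot T/P$. Let $Y_T$ be the normalization of $(Y\times_BT)_{\rm red}$. After a Frobenius base change, $Y_T\to T$ is smooth at $(x,t_i)$, and its fiber over $t_i$ is irreducible, generically reduced and finite birational over $F$.

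Let $E$ be the exceptional divisor of the blow-up of $\m_x\cO_{Y_T}$. Curves dominating $T$ do not map into $F$, so $A-\lambda_0E$ is pseudo-effective by (F2). Hence $2A-\lambda_0E$ is big. Take a non-zero section $s$ of $j(2A-\lambda_0E)$.

At $(x,t_i)$, choose formal coordinates $(t,u_1,\dots,u_d)$ in which the lifted arc is $u=0$. Let $v$ be the monomial valuation with $v(t)=1$ and $v(u_l)=\mu_i$. Then $v(\m_x)\ge\mu_i$. If $s$ vanishes to order $r_i$ along the fiber over $t_i$, the last remark of Step~1 gives
$$j\lambda_0\mu_i\le v(s)\le r_i+2jw\mu_i.$$
Intersecting $\dv s$ with $A^d$, we get $2A^{d+1}\cdot Y_T\ge(\lambda_0-2w)(\sum\mu_i)A^d\cdot F$, as claimed. It follows that $D$ is big, and that $D_X/\lambda_1$ is a base divisor because $\mathfrak c\cO_x\subseteq\m_x^P$.
\end{step}

\begin{step}
We show that $K_{X_e}\preceq(8nQ/\lambda_1)D_X$ for $e\gg0$. By Step~3 and the argument for (F1), $H^0(B,jD)$ spans $\cO_b/\mathfrak c^l$ for $l\le\lambda_1j/2P$ and large divisible $j$. Take such a $j$ between $3nQ/\lambda_1$ and $4nQ/\lambda_1$. Then $H^0(B,jD)$ and $\cO_b$ span the same subspace of $\cO_x/\m_x^{[Q]}$. In other words, $H^0(B,jD)$ spans $K_e$ over $K^Q$.

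Let $\varpi:X_e\to X^{(Q)}$, and let $M$ be the divisor on $X_e$ given by $jD$. Then $\varpi_*\cO(M)$ is generically generated, so its determinant is effective. Duality and $K_X\sim0$ give $2c_1(\varpi_*\cO(M))=\varpi_*(2M-K_{X_e})$, which proves the claim.
\end{step}

\begin{step}
We bound $D_X$. Let $e\gg0$, and let $j=Q/2w+O(1)$ be a multiple of $m$. The scheme $Y_b$ has no embedded components. So $\cO_{Y_b}$ has a finite filtration whose quotients embed in $\cO_F(j_0A)$ for some $j_0$. By Artin--Rees, a non-zero section of $jA$ on $Y_b$ has $\m_x$-adic order at most $jw+O(1)<Q$. Since $\Bbbk\otimes_{K_e}K=\cO_{Y_b,x}/\m_x^{[Q]}$, a $K_B$-basis of the generic fiber of $\mathcal V_j$ is linearly independent over $K_e$.

Let $\pi:X\to X_e$. The sheaf $\mathcal V_j$ is generated by $V^{j/m}\subseteq R_j$. So in codimension one on $X$ we have injections
$$f^*\mathcal V_j\hookrightarrow\pi^*\pi_*\cO_X(jL)\hookrightarrow\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\cO_X(jL)/I^{[Q]}\big)\otimes\cO_X(K_{X_e}).$$
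The second is the trace for the closed immersion $X\times_{X_e}X\subseteq X\times_{X^{(Q)}}X$, whose relative dualizing sheaf is the pullback of $\omega_{X_e}^{-1}$. The $N_j$-th exterior power of the composite extends to $X$. By Lemma~\ref{lem:slope} and (F2),
$$c_1(\mathcal V_j)_X/N_j\preceq(j+c_0nQ)L+K_{X_e}.$$
Divide by $j$, use Step~4 and let $e\to\infty$. We obtain
$$D_X\preceq(1+2c_0nw)L+(16nw/\lambda_1)D_X.$$
As $\lambda_1$ is unbounded, $D_X\preceq2(1+2c_0nw)L$. With Steps~3 and~4, this gives (2) and (3).\qedhere
\end{step}
\end{proof}

\section{Divisors with large Seshadri constant}\label{sec:balanced}
\subsection{Two lemmas on valuations}
In this subsection $F$ is a projective variety of dimension $d\ge1$ over an algebraically closed field $\kappa$ of any characteristic, and $\theta\ne0$ is a rational $d$-form. Brackets are formed with $\theta$, and
$$\langle f_1,\dots,f_d\rangle:=d\log f_1\wedge\dots\wedge d\log f_d/\theta.$$
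We call a non-trivial real valuation $v$ of $\kappa(F)/\kappa$ \emph{logarithmic} if $v\langle f_1,\dots,f_d\rangle\ge0$ for all non-zero $f_i$.

\begin{lem}\label{lem:noplace}
Suppose that $\theta$ is regular at every divisorial valuation. In positive characteristic, suppose also that $C\theta\in\kappa^*\theta$. Then there is no logarithmic valuation.
\end{lem}
\begin{proof}
Let $v$ be logarithmic. Suppose first that $v$ is centered at a smooth point of some model. Take \'etale coordinates $f_i$ there, with $f_1$ vanishing at the center. Then $\theta=u\,df_1\wedge\dots\wedge df_d$ with $u$ regular, so $v\langle f\rangle=-v(uf_1\cdots f_d)<0$, a contradiction. Such a model exists in characteristic zero by Hironaka's theorem. In characteristic $p$ it exists if $v$ is Abhyankar \cite{KK05}, which we now prove.

We may assume $C\theta=\theta$. By Kato's theorem \cite[\S2]{BK86}, a Cartier-fixed form is a sum of logarithmic forms. Thus $1$ is a sum of elements $\langle f\rangle$, and one of them has $v\langle f\rangle=0$.

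Suppose that the initial forms of these $f_i$ in $\mathrm{gr}_v\kappa(F)$ are algebraically dependent over $\kappa$. Take a weighted homogeneous relation $P$ of least degree. It is not a $p$-th power, so some $\partial_iP$ is non-zero and is not a relation. Then $v(P(f))>v(f_i\partial_iP(f))$. Replacing $f_i$ by $P(f)$ multiplies $\langle f\rangle$ by $f_i\partial_iP(f)/P(f)$, which makes its value negative. This is impossible. So the initial forms are independent, and $v$ is Abhyankar.
\end{proof}

Let $V\subset\kappa(F)$ define a projective embedding of $F$. Let $\cR=\bigoplus_{j\ge0}\cR_j$ be a graded algebra with $V^j\subseteq\cR_j\subseteq\kappa(F)$ and $[\cR_j,\dots,\cR_j]\subseteq\cR_{(d+1)j}$. A \emph{degree} on $\cR$ is a function $\deg$ from homogeneous elements to $\mathbb R\cup\{-\infty\}$ with $\deg0=-\infty$, invariant under $\kappa^*$, such that
\begin{gather*}
\deg(h+h')\le\max\{\deg h,\deg h'\},\qquad\deg(hh')\le\deg h+\deg h',\\
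\deg(h^l)=l\deg h,\qquad\deg[h_0,\dots,h_d]\le\textstyle\sum\deg h_i.
\end{gather*}

\begin{lem}\label{lem:shilov}
Let $\deg$ be a degree, let $0\ne s_0\in V$, and let $t>\deg s_0$. Suppose that for every non-zero $s\in V^j$ and all $l\gg0$, the space $sV^l$ contains an element of degree at least $lt$. Then there is a logarithmic valuation.
\end{lem}
\begin{proof}
Choose $s\in V^j$, divisible by $s_0$, such that $F_s=\{s\ne0\}$ is smooth and $\theta$ generates its canonical sheaf. For large $l$ there is $g=sh_1\cdots h_l$ with $h_i\in V$ and
\begin{equation}\label{eq:g}
\deg g>\deg s+l\deg s_0.
\end{equation}

We use the smoothing procedure of \cite[1.3.2]{BGR84}. For a degree $\delta$ and an element $a$ with $\delta(a)$ finite, put $\delta_a(h):=\lim_i(\delta(ha^i)-i\delta(a))$. This is again a degree, because $[a^ih_0,\dots,a^ih_d]=a^{i(d+1)}[h_0,\dots,h_d]$. It satisfies $\delta_a\le\delta$ and $\delta_a(ah)=\delta(a)+\delta_a(h)$.

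Consider the degrees $\delta\le\deg$ with $\delta(g)=\deg g$ and $\delta(gh)=\delta(g)+\delta(h)$ for all $h$. This set contains $\deg_g$, and it is stable under infima of chains and under $\delta\mapsto\delta_a$. By Zorn's lemma it has a minimal element $\delta$, which is therefore additive on all products.

The homogeneous elements with $\delta=-\infty$ generate a prime ideal that does not contain $s$. The corresponding ideal of $\cO(F_s)$ is stable under the derivations $[1,f_1,\dots,f_{d-1},\cdot\,]$. These span the tangent sheaf, so the ideal is zero. Since $V$ is birational, $\delta$ is finite on all non-zero homogeneous elements.

Thus $v(h/h'):=\delta(h')-\delta(h)$ is a valuation, and it is non-trivial by \eqref{eq:g}. It is logarithmic, because $\langle h_1/h_0,\dots,h_d/h_0\rangle=[h_0,\dots,h_d]/(h_0\cdots h_d)$.
\end{proof}

\subsection{Integral divisors on small fibers}
Keep the setting of Proposition~\ref{prop:fibration}. A $\mathbb Q$-divisor $\Xi$ is \emph{negligible} if $\Xi\preceq\delta L$ for a negligible $\delta$. A prime divisor of $X$ is \emph{vertical} if its valuation is non-trivial on $K_B$, and \emph{horizontal} otherwise.

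\begin{prop}\label{prop:gap}
Suppose that $X$ is weakly ordinary. Then there do not exist a negligible integral divisor $\Lambda$ and an effective vertical $\mathbb Q$-divisor $H\preceq L$ such that $\Lambda+tH$ is big and $\eps(\Lambda+tH)\ge t/4$ for every fixed integer $t>0$.
\end{prop}
\begin{proof}
Assume that they exist. Let $w$ be a fixed upper bound for $w_F(L)$. Let $\kappa_0$ and $\kappa$ be the perfect and the algebraic closure of $K_B$. We regard $F$ as a variety over $\kappa_0$ or $\kappa$. Its function field over $\kappa_0$ is $\overline K:=K\kappa_0=\bigcup_eK_e^{1/Q}$.

Elements of $\overline K$ have divisors on $X$ with rational coefficients. Put $\overline R_0(D):=\{h\in\overline K\mid\dv h+D\ge0\}$, and let $\overline R(D)\subset\kappa(F)$ be its $\kappa$-span. Taking $Q$-th powers, we see:
\begin{itemize}
\item[$(\dagger)$] if $D\preceq tL$, then non-zero elements of $\Bbbk\otimes_\kappa\overline R(D)$ have order at most $tw$ at $x\in F$.
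\end{itemize}

\setcounter{step}{0}
\begin{step}
We construct a form on $F$. Let $\omega_e\in\Omega^n_{K_e}$ be the trace of $\omega$. It is non-zero, because its trace to $K^Q$ is $C^e\omega$. Like $\omega$, it is regular at every divisorial valuation. Put $\Xi_e:=\frac1Q\dv\omega_e$, where the divisor is taken on $X_e$. By Proposition~\ref{prop:fibration}~(3), $\Xi_e$ is effective and negligible for $e\gg0$.

Let $b_1,\dots,b_{n-d}$ be a $p$-basis of $K_B$. For $e\gg0$ the extension $K_e/K_B$ is separable, so $\omega_e=\theta_e\wedge db_1\wedge\dots\wedge db_{n-d}$ with $\theta_e\in\Omega^d_{K_e/K_B}$. Taking $Q$-th roots, we regard $\theta_e$ as a form on $F$. The trace from $K_e$ to $K_{e+1}=K_e^pK_B$ is the relative Cartier operator, so $C\theta_e=\theta_{e+1}$ on $F$. Expanding in a $p$-basis of $K_e$ that contains the $b_i$, we find
$$(\theta_{e+1}/\theta_e)^{pQ}=\sum_{0\le\beta_i<p}b^\beta r_\beta^p,\qquad r_\beta:=C\Big(\prod_ib_i^{p-1-\beta_i}\,\omega_e\Big)\Big/\omega_e\in K_e.$$

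The Cartier operator preserves regular forms. So $\dv r_\beta+Q\Xi_e+D_0\ge0$ for an effective $D_0$ independent of $e$. Thus $1$ and $r_\beta^{1/Q}$ lie in $\overline R(\Xi)$ for a negligible $\Xi$, and $(\dagger)$ forces $r_\beta\in K_B$. Hence, for $e\gg0$, all the $\theta_e$ are $\kappa_0$-multiples of one form $\theta$, and $C\theta\in\kappa_0^*\theta$.

A given divisorial valuation of $\overline K/\kappa_0$ restricts, for $e\gg0$, to a valuation of $K_e$ whose ring is essentially smooth over $K_B$. So $\theta$ is regular at it. For a horizontal prime divisor of $X$, the order of $\theta$ is the coefficient of $\Xi_e$ for $e\gg0$.
\end{step}

\begin{step}
Put $\psi_F(h):=C(h\theta)/\theta$. Call $D$ \emph{$\overline K$-integral} if each of its coefficients is the order of an element of $\overline K$ along the corresponding prime divisor. At vertical prime divisors these orders are dense in $\mathbb Q$. We claim:
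\begin{itemize}
\item[$(\ddagger)$] if $D$ is $\overline K$-integral and $h\in\overline R_0(Q'D)$, then $\psi_F^{e'}(h)\in\kappa_0^*\cdot\overline R_0(D+\Xi_e)$ for all $e\gg0$.
\end{itemize}
Indeed, up to a scalar, $\psi_F^{e'}(h)^Q=\mathrm{Tr}(h^{Q/Q'}\omega_{e-e'})/\omega_e$. At a prime divisor, write $h=a^{Q'}h_0$, where $a^{-1}\in\overline K$ is a local equation of $D$ and $h_0$ is regular. Only finitely many $a$ are needed, and $a^Q\in K_e$ for $e\gg0$. The trace is $K_e$-linear and preserves regular forms, which proves the claim.
\end{step}

\begin{step}
We define a degree. In the ultraproduct of the fields $\kappa(F)$, for a fixed $j$ and a fixed rational $t\ge0$, let $\cR_j^t$ consist of the elements that lie in $\overline R(j\Lambda+tH+\Xi)$ for some effective negligible $\Xi$. We may always round down $\Xi$ at horizontal divisors, so that it is $\overline K$-integral there. The $\cR_j^t$ are vector spaces, increasing in $t$, and $\cR_i^s\cR_j^t\subseteq\cR_{i+j}^{s+t}$. By $(\dagger)$, a non-zero $\Bbbk$-combination of finitely many elements of $\cR_j^t$ has order at most $(t+1)w$ at $x$.

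On $\cR_j:=\bigcup_t\cR_j^t$, put $\deg h:=\inf\{t\mid h\in\cR_j^t\}$. Two axioms need proof.

Suppose that $h\in\cR_j^s$ and $h^l\in\cR_{lj}^{lt}$. Dividing $Q'$ by $l$ with remainder, we get
$$h^{Q'}\in\overline R\big(Q'(j\Lambda+tH+\Xi)+lsH\big)$$
for a negligible $\Xi$ and all $Q'$. Take $Q'$ large, round up slightly at vertical divisors, and apply $(\ddagger)$. Since $\psi_F^{e'}(h^{Q'})\in\kappa^*h$, we obtain $h\in\cR_j^t$. So $\deg h^l=l\deg h$.

Next, let $h_i\in\overline R_0(D_i)$ be non-zero, where $D_i=j\Lambda+t_iH+\Xi$. At horizontal divisors the $D_i$ agree. So by Step~1, the horizontal poles of $[h_0,\dots,h_d]$ are bounded by $\sum D_i+\Xi_e$. The function $[h_0,\dots,h_d]/\prod h_i=\langle h_1/h_0,\dots,h_d/h_0\rangle$ is fixed by $\psi_F$. Apply $(\ddagger)$ to it, with $e'$ large and with a $D$ whose vertical coefficients are arbitrarily small. We see that a scalar multiple of it has vertical poles bounded by a negligible effective divisor. Hence $[h_0,\dots,h_d]\in\cR_{(d+1)j}^{\sum t_i}$. By multilinearity, the bracket axiom holds.
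\end{step}

\begin{step}
We pass to a limit variety. For a fixed integer $t$, let $V_t$ be the $\kappa$-span of all $\psi_F^{e'}(R(Q'(\Lambda+tH)))$. These spaces increase with $t$, and $V_t\subseteq\cR_1^t$ by $(\ddagger)$. So $\dim V_t$ is bounded.

If $t>8(n+r)$, then (F1) and $\psi_F^{e'}(\m^{(n+r)Q'})\subseteq\m^{r+1}$ show that $V_t$ separates $r$-jets at any two distinct generic points of $F$. Fix $t_0>8n$, an element $0\ne s_0\in V_{t_0}$, an integer $r>(t_0+2)w$, and an integer $t>8(n+r)$. Put $V:=V_t$. It maps $F$ birationally onto its image, by which we replace $F$. By $(\dagger)$ applied to the powers of $V$, this image has degree at most $((t+1)w)^d$.

The varieties $F$ thus form a bounded family. Their ultraproduct defines a variety $F_\infty$ over the ultraproduct $\kappa_\infty$ of the fields $\kappa$, and $\kappa_\infty(F_\infty)$ consists of the sequences of rational functions of bounded degree.

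The form $\theta$ has bounded degree too, since it is a section of the dualizing sheaf of a birational projection of $F$ onto a hypersurface. So it defines a non-zero form $\theta_\infty$. Every prime divisor on a smooth model of $F_\infty$ spreads out to almost all $\nu$, so $\theta_\infty$ is regular at all divisorial valuations. If $\kappa_\infty$ has positive characteristic, then $p$ is constant and $C\theta_\infty\in\kappa_\infty^*\theta_\infty$.

Intersect each $\cR_j$ with $\kappa_\infty(F_\infty)$. Let $0\ne s\in V^j$ and fix $l\ge1$. Then $\Bbbk\otimes sV^l$ contains an element of order at least $lr>(l(t_0+1)+1)w$ at $x$. So $sV^l$ contains an element of degree at least $l(t_0+1)$, while $\deg s_0\le t_0$. Lemma~\ref{lem:shilov} gives a logarithmic valuation on $F_\infty$, and this contradicts Lemma~\ref{lem:noplace}.\qedhere
\end{step}
\end{proof}

\subsection{Choice of the divisor}
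\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Suppose that the theorem fails. Since $\vol(L)\le w_X(L)^n$, there is a sequence of weakly ordinary $X$ such that $w_X(L)\ge\nu\,\eps(L)$ for every big $L$. The first two steps are carried out for each $\nu$ separately.

\setcounter{step}{0}
\begin{step}
For a big class $L\in N^1(X)_{\mathbb R}$, let $\tau(L)$ be the supremum of $\sum t_i$ over all base divisors $H_i$ and $t_i\ge0$ such that $L-\sum t_iH_i$ is big. Every base divisor has degree at least one on a generic complete intersection curve, so $\tau$ is finite. It is homogeneous and concave. Taking $K_B=K$ shows that $\tau\ge\eps$.

Choose an ample $\mathbb Q$-divisor $L^\circ$ with $\tau(L^\circ)\le1$, and a linear form $\alpha\ge\tau$ with $\alpha(L^\circ)=\tau(L^\circ)$. Then $\alpha$ is non-negative on pseudo-effective classes and at least $1$ on base divisors.

Let $\eta>0$ be small. Write $L^\circ\equiv L_0+\sum t_iH_i$ with $L_0$ big, $H_i$ effective base divisors, $t_i$ rational and $\sum t_i\ge\tau(L^\circ)-\eta$. Then
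$$\alpha(L_0)+\sum t_i(\alpha(H_i)-1)\le\eta.$$
Move the terms with $\alpha(H_i)>2$ into $L_0$; afterwards $\alpha(L_0)\le2\eta$. Among the remaining $H_i$, select at most $n$ such that the fields of all the others are algebraic over the compositum of their fields. Let $H$ be the sum of $\sum t_iH_i$ and of the selected $H_i$. Then $L^\circ\preceq L_0+H$, and for $1\le T\le1/2\eta$,
\begin{equation}\label{eq:range}
\eps(L^\circ)\le\eps(TL_0+H)\le\alpha(TL_0+H)\le2n+2.
\end{equation}
\end{step}

\begin{step}
By Dirichlet's theorem there is $r_0$ with the following property. For every class $D$, there are $1\le r\le r_0$ and an integral divisor $\Lambda$ with $-L^\circ\preceq\Lambda-rD\preceq L^\circ$. Take an integer $N\ge\nu/\eps(L^\circ)$ and put $N':=r_0N+1$. These numbers do not depend on $\eta$. So if $\eta$ is small enough, \eqref{eq:range} gives a power $T$ of $N'$ with $N'T\le1/2\eta$ and
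$$\eps(N'TL_0+H)\le2\,\eps(TL_0+H).$$
Apply Dirichlet's theorem to $NTL_0$. We get an integral divisor $\Lambda$ with
\begin{equation}\label{eq:Lambda}
(NT-1)L_0-H\preceq\Lambda\preceq N'TL_0+H.
\end{equation}
\end{step}

\begin{step}
Choose a rational $M$ such that $L:=M(N'TL_0+H)$ satisfies $n<\eps(L)\le2n$, and apply Proposition~\ref{prop:fibration} to $L$. By its part (2), $\alpha(L)$ is unbounded. By \eqref{eq:range}, $M$ is unbounded, and so is $N/M\ge\nu/2n$. In particular $\Lambda\preceq L/M$ is negligible.

For each fixed $t>0$, \eqref{eq:Lambda} gives $\Lambda+tMH\succeq\frac{tM}2(TL_0+H)$. Hence $\eps(\Lambda+tMH)\ge t/4$.

Finally, we check that $H$ is vertical. Let $H_i=(D_i)_X$ be a selected divisor. The pullback of $MD_i$ is a nef part of $L$, and $M>w_F(L)$. By (F3), the curves that are $M$-short for it are dense in $F$. By the definition of a base divisor, the field of $H_i$ is constant on these curves, so it is contained in $K_B$. The fields of the other $H_i$ are then contained in $K_B$ too.

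Thus $\Lambda$ and $MH$ contradict Proposition~\ref{prop:gap}.\qedhere
\end{step}
\end{proof}

\section{Rational points}\label{sec:points}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Curves of genus one have rational points, so let $n\ge2$. A Frobenius splitting is a non-zero section of $(1-p)K_X$. As $K_X\equiv0$, the class $K_X$ is torsion of order prime to $p$. The associated cyclic cover $X'\to X$ is \'etale and geometrically connected, and $K_{X'}\sim0$. The splitting extends along \'etale maps, so $X'$ is weakly ordinary. By Theorems~\ref{thm:balanced} and~\ref{thm:criterion}, $X'$ has a rational point once $q$ exceeds a constant depending only on $n$. Hence so does $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
If $X$ is weakly ordinary, apply Theorem~\ref{thm:main}. Otherwise Frobenius is zero on $H^n(X,\cO_X)$. In case $(b)$, a power of the generator spans this group, so Frobenius kills the generator. Thus in both cases Frobenius is nilpotent on $H^i(X,\cO_X)$ for all $i>0$. Let $\phi$ be the $q$-th power Frobenius. Fulton's formula \cite{Ful78} states that, in $\mathbb F_q$,
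$$\#X(\mathbb F_q)=\sum_i(-1)^i\operatorname{tr}\big(\phi^*\mid H^i(X,\cO_X)\big).$$
So $\#X(\mathbb F_q)\equiv1\pmod p$.
\end{proof}

\end{document}
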